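# On determining a scatterer from the echoes of a single antenna over a finite time interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inverse backscattering problem for the time-domain Maxwell system. One antenna transmits a pulse and records its own voltage for a finite time, and the experiment is repeated with the antenna in other configurations. We prove that, for every antenna shape that is not radially symmetric, these monostatic records determine the full multistatic response of an arbitrary reciprocal scatterer. The loss of observation time is a constant independent of the scatterer. In particular, finite records determine smooth permittivity and permeability, with no smallness or geometric assumption. For the spherical antenna of the enclosure method, we prove that records with one polarization determine an obstacle and its Leontovich impedance in the optimal time. The obstacle may be non-convex and disconnected, and the impedance may take the matched value. In both results it suffices to move the antenna along almost any smooth curve, however short.

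AMS: 35R30, 35Q61, 78A46, 35A18, 32U15

## 1. Introduction

This paper asks how much of a scatterer can be found when the transmitter and the receiver are the same antenna. This is the measurement made in synthetic aperture radar, and it underlies Ikehata's time domain enclosure method for the Maxwell system [14, 15].

We use units in which the background has permittivity and permeability $1$. A *scatterer* consists of the following.

- A bounded open set $D\subset\mathbb R^3$, possibly empty, with $C^1$ boundary and connected exterior $\Omega=\mathbb R^3\setminus\overline D$, and a positive continuous function $\lambda$ on $\partial D$.
- Real symmetric matrix functions $\epsilon,\mu,\sigma\in L^\infty(\Omega)$, equal to $I,I,0$ outside a bounded set, with $\epsilon,\mu$ uniformly positive definite and $\sigma\ge0$.

We call it an *obstacle* if $(\epsilon,\mu,\sigma)=(I,I,0)$ everywhere. The fields generated by a current $J$ solve
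$$
\epsilon\,\partial_tE+\sigma E-\nabla\times H=J,\qquad \mu\,\partial_tH+\nabla\times E=0\quad\text{in }\Omega\times(0,\infty),\tag{1.1}
$$
with zero initial values and the Leontovich condition
$$
\nu\times H=\lambda E_T\quad\text{on }\partial D\times(0,\infty).\tag{1.2}
$$
Here $\nu$ points out of $D$ and $E_T=\nu\times(E\times\nu)$. The matched impedance is $\lambda=1$.

The antenna is a nonempty open set $B\subset\{|x|\le\ell\}$. Its *configuration*
$$
c=(p,Q,a)\in\mathcal M=\mathbb R^3\times SO(3)\times S^2
$$
specifies position, attitude and polarization. Fix a pulse $f\in L^2(0,\infty)$ with $0\in\operatorname{supp}f$. The current and the *record* are
$$
J=f(t)\chi_{p+QB}(x)\,a,\qquad v(c,t)=\int_{p+QB}a\cdot E(x,t)\,dx.\tag{1.3}
$$
When $B$ is a ball, the indicator function of [15] is
$$
I(\tau,T)=-\tau\int_0^Te^{-\tau t}f(t)\,dt\cdot\int_0^Te^{-\tau t}\,(v-v_0)(c,t)\,dt,
$$
where $v_0$ is the record without a scatterer. Knowing $I(\cdot,T)$ is thus the same as knowing the record on $(0,T)$.

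**Problem.** Given $v(c,t)$ for $0<t<T$ and for $c$ in a small set of configurations, determine the scatterer.

### 1.1 The statement of the results

A subset of $\mathbb R^n\subset\mathbb C^n$ is *pluripolar* if it is locally contained in the set where a plurisubharmonic function $\not\equiv-\infty$ equals $-\infty$. On $\mathcal M$ we use real-analytic charts. A set is *nowhere pluripolar* if none of its nonempty relatively open subsets is pluripolar. Open sets are nowhere pluripolar, and so is almost every smooth curve (Proposition 1.4).

We call $B$ *radial* if $\chi_B$ is, almost everywhere, a function of the distance to some point.

**Theorem 1.1.** *Assume that $B$ is not radial. Let $R_0>0$, and let $K\subset\mathcal M$ be a compact non-pluripolar set on which $|p|>R_0+\ell$. There is a constant $C=C(R_0,B,K)$ with the following property.*

*Suppose that two scatterers contained in $\{|x|<R_0\}$ have the same records for $c\in K$ and $0<t<T$. Then, for every square integrable current supported in $\{|x|>R_0\}$, their fields coincide for $|x|>R_0$ and $t<T-C$.*

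So one antenna carries as much information as a full array of independent transmitters and receivers. Known theorems for full data can therefore be applied to backscattering data.

**Corollary 1.2.** *In Theorem 1.1 let $D_1=D_2=\emptyset$, and let $\epsilon_j,\mu_j,\sigma_j$ be smooth and scalar.*

*(i) If $\sigma_j=0$, $\epsilon_j\mu_j\le\Lambda^2$ and $T>C+2(R_0+2)\Lambda$, then $\epsilon_1=\epsilon_2$ and $\mu_1=\mu_2$.*

*(ii) If $T=\infty$, then $(\epsilon_1,\mu_1,\sigma_1)=(\epsilon_2,\mu_2,\sigma_2)$.*

The ball used in the enclosure method is radial, and rotating it gives nothing new. It nevertheless determines obstacles, with one polarization and with no loss of time.

**Theorem 1.3.** *Let $B=\{|x|<\eta\}$ and fix $a\in S^2$. Let $(D_j,\lambda_j)$, $j=1,2$, be obstacles. Let $K\subset\mathbb R^3$ be a nonempty, nowhere pluripolar set such that $p+\overline B\subset\Omega_1\cap\Omega_2$ for $p\in K$. For $x\in\overline{\Omega_j}$, let $d_j(x)$ be the infimum of the lengths of paths from $K$ to $x$ that lie in $\Omega_j$, except possibly for the end point.*

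*If the records agree for $p\in K$ and $0<t<T$, then, with $L=T/2+\eta$,*
$$
\{x\in\Omega_1:d_1<L\}=\{x\in\Omega_2:d_2<L\},\qquad
\{x\in\partial D_1:d_1<L\}=\{x\in\partial D_2:d_2<L\},
$$
*and $\lambda_1=\lambda_2$ on the latter set. In particular, $(D_1,\lambda_1)=(D_2,\lambda_2)$ if $d_j<L$ on $\partial D_j$ for $j=1,2$.*

The value of $L$ is optimal. By finite propagation speed, adding a component at distance greater than $L$ from $K$ does not change the records.

**Proposition 1.4.** *Let $U$ be a neighbourhood of $0$ in $C^\infty([0,1];\mathbb R^n)$. There is a random function $\varphi$, with values in a compact subset of $U$, such that for every smooth curve $\gamma_0$, almost surely no subarc of $\gamma_0+\varphi$ is pluripolar.*

Thus admissible curves are dense, and prevalent in the sense of [13]. We take $n=3$ for Theorem 1.3, and $n=8$ in a chart of $\mathcal M$ for Theorem 1.1.

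Let us compare these results with earlier work. In [15] the indicator function gives the distance to $D$ and the sign of $\lambda-1$, provided that $\lambda-1$ keeps a strict sign. The sequel [16] extracts the impedance at the nearest points. These results are constructive and use one antenna position, but they concern only the first reflection.

Backscattering from convex obstacles goes back to Majda [25]. Recently Li and Liu [24] proved uniqueness for convex acoustic impedance obstacles from point-source backscattering on a sphere, allowing the matched value at only finitely many points. For potentials, Rakesh and Uhlmann [28] proved uniqueness under an angular control condition. For monostatic radar there are analyses of the linearized problem, such as [30], and numerical methods that account for multiple scattering [2, 7]. The monostatic–bistatic "equivalence theorem" of radar engineering [18] is an approximation for small bistatic angles. We know of no earlier exact equivalence of this kind, and of no earlier finite-time uniqueness theorem for general media or general obstacles from monostatic data.

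Several of our tools are borrowed.

- Moving a point source up to the boundary is the singular source argument of Isakov [17], Kirsch and Kress [19] and Potthast [27]. It would suffice for Theorem 1.3 if $K$ were open and $T=\infty$. The new point is a sharp continuation theorem in finite time for the diagonal of the Green tensor, which itself satisfies no wave equation.
- Support theorems based on the microlocal Holmgren theorem follow Boman and Quinto [1].
- Gaussian regularization in time is used as in Robbiano [29] and Tataru [31].
- Lemma 2.2 is related to Lawton's theorem on radial phase retrieval [22].
- The first smooth non-pluripolar curve, in $\mathbb C^2$, is due to Diederich and Fornæss [6]; see also [4]. The link between Vandermonde determinants and pluripolarity is due to Levenberg and Taylor [23].

Section 2 derives the theorems from four lemmas. Lemmas 2.1 and 2.2 are proved in Section 3. They say that translating the antenna gives weighted averages of the scattering amplitude over certain circles, and that rotating it resolves each circle. Lemmas 2.3 and 2.4 are proved in Section 4, and Proposition 1.4 in Section 5. Section 6 lists what remains open.

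## 2. Proof of Theorems 1.1 and 1.3

### 2.1 Preliminaries

Suppose that $F$ is holomorphic in $\operatorname{Re}\tau>0$ and $|F|\le C|\tau|^Ne^{A\operatorname{Re}\tau}$ for $\operatorname{Re}\tau\ge1$. Then $F$ is the Laplace transform of a distribution supported in a half-line. Let $\mathsf t(F)$ be the infimum of its support, with $\mathsf t(0)=+\infty$. We use three standard consequences of the Paley–Wiener, Phragmén–Lindelöf and Titchmarsh theorems.

**(L1)** $\mathsf t(F)=-\limsup_{\tau\to+\infty}\tau^{-1}\log|F(\tau)|$. Moreover, if $\mathsf t(F)\ge T$ and $|F|\le C|\tau+b|^N$ on $\operatorname{Re}\tau=1$ for some $b\ge0$, then $|F|\le C|\tau+b|^Ne^{-T(\operatorname{Re}\tau-1)}$ for $\operatorname{Re}\tau\ge1$.

**(L2)** $\mathsf t(F_1F_2)=\mathsf t(F_1)+\mathsf t(F_2)$.

**(L3)** The inequality $\mathsf t\ge T$ is preserved by pointwise limits of uniformly bounded families. Hence it is preserved by integration and differentiation in parameters.

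Let $X(\Omega)=\{E\in L^2:\nabla\times E\in L^2,\ E_T\in L^2(\partial D)\}$. After Laplace transformation, (1.1)–(1.2) says that $E\in X(\Omega)$ and, for all $E'\in X(\Omega)$,
$$
\int_\Omega\Big(\frac1\tau\mu^{-1}\nabla\times E\cdot\nabla\times E'+(\tau\epsilon+\sigma)E\cdot E'\Big)dx+\int_{\partial D}\lambda E_T\cdot E'_T\,dS=\int_\Omega J\cdot E'\,dx.\tag{2.1}
$$
This bilinear form is symmetric, and it is coercive for $\operatorname{Re}\tau>0$. So the time-domain problem is governed by a contraction semigroup. The map $J\mapsto E$ is symmetric, holomorphic in $\tau$, and bounded on $L^2$ by $C/\operatorname{Re}\tau$.

Consider two scatterers and an open set $G$ in which both are vacuum. Let $W(x,y,\tau)$ be the kernel, on $G\times G$, of $J\mapsto E_1-E_2$. Then
$$
(\Delta_x-\tau^2)W=0,\qquad \nabla_x\cdot W=0,\qquad W(x,y,\tau)=W(y,x,\tau)^T.\tag{2.2}
$$
Apply interior estimates in each variable, on balls of radius $(|\tau|+1/h)^{-1}$. They show that $\partial_x^\alpha W(x,\cdot,\tau)\in L^2(G)$ and that
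$$
|\partial^\alpha_{x,y} W|\le C_\alpha|\tau+1/h|^{|\alpha|+3}\qquad(\operatorname{Re}\tau\ge1)\tag{2.3}
$$
whenever $x$ and $y$ are at distance at least $h$ from $\partial G$.

Put $\Phi(x)=e^{-\tau|x|}/4\pi|x|$. Let $\chi$ be smooth and supported in $G$, with $\nabla\chi$ compactly supported. Inverting $\tau^2-\Delta$ on $L^2$ in each variable gives
$$
\chi(x)\chi(y)W(x,y,\tau)=\iint\Phi(x-x')\Phi(y-y')\rho(x',y',\tau)\,dx'dy',\qquad
\rho=[\Delta,\chi]_x[\Delta,\chi]_yW.\tag{2.4}
$$
The density $\rho$ has compact support and is bounded by $C|\tau|^N$ for $\operatorname{Re}\tau\ge1$.

The difference of the two records has Laplace transform $\hat f(\tau)V(c,\tau)$, where
$$
V(c,\tau)=\int_{p+QB}\int_{p+QB}a\cdot W(x,y,\tau)a\,dx\,dy.
$$
Since $\mathsf t(\hat f)=0$, (L2) shows that the records agree on $(0,T)$ exactly when
$$
\mathsf t(V(c,\cdot))\ge T.\tag{2.5}
$$

### 2.2 Proof of Theorem 1.1

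Take $G=\{|x|>R_0\}$. Choose $R$ with $R_0<R<\min_K|p|-\ell$, and take $\chi=1$ on $\{|x|\ge R\}$ in (2.4). Define
$$
\mathcal A(\theta,\theta',\tau)=\iint e^{\tau(\theta\cdot x+\theta'\cdot y)}\rho(x,y,\tau)\,dx\,dy,\qquad
\beta(\zeta)=\int_Be^{-\zeta\cdot x}\,dx.
$$
For $\theta,\theta'\in S^2$, $\mathcal A$ is the far-field pattern of $W$ in both variables. It is therefore independent of $\chi$, and (2.2) gives
$$
\theta^T\mathcal A=0,\qquad \mathcal A\theta'=0,\qquad \mathcal A(\theta,\theta')=\mathcal A(\theta',\theta)^T.\tag{2.6}
$$

Given $e\in S^2$, let $\omega_\phi$ parametrize the unit circle orthogonal to $e$. Put $\theta_\phi=se+\sqrt{1-s^2}\,\omega_\phi$ and
$$
\Sigma(\phi)=a\cdot\mathcal A(\theta_\phi,\theta_{\phi+\pi},\tau)a,\qquad
\Pi(\phi)=\beta(\tau Q^{-1}\theta_\phi)\,\beta(\tau Q^{-1}\theta_{\phi+\pi}),
$$
$$
M(s,\tau)=\frac1{2\pi}\int_0^{2\pi}\Sigma(\phi)\Pi(\phi)\,d\phi.\tag{2.7}
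$$
We write $\Sigma_m$ and $\Pi_m$ for the Fourier coefficients in $\phi$.

**Lemma 2.1.** *There is $C_1=C_1(R_0,\ell,K)$ such that, if (2.5) holds on $K$, then $\mathsf t(M(s,\cdot))\ge T-C_1$ for all $e,Q,a$ and all $s\in(-1,1)$.*

**Lemma 2.2.** *Suppose that $B$ is not radial. For every $e\in S^2$ and every even $m$, there are $Q\in SO(3)$ and $\tau>0$ such that $\Pi_m\ne0$ at $s=0$.*

Compose $Q$ with the rotation through $\psi$ about $e$. This replaces $\Pi(\phi)$ by $\Pi(\phi-\psi)$. Taking Fourier coefficients of (2.7) in $\psi$, we obtain from Lemma 2.1
$$
\mathsf t(\Sigma_m\Pi_{-m})\ge T-C_1.
$$

As a function of $\tau$, $\Pi_{-m}$ is the Laplace transform of a distribution supported in $[-2\ell,2\ell]$. Let $m$ be even. By Lemma 2.2 and analyticity in $s$, we can choose $Q$ so that this distribution is nonzero for all $s\in(-1,1)$ outside a discrete set. For these $s$, (L2) gives
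$$
\mathsf t(\Sigma_m)\ge T':=T-C_1-2\ell,
$$
and (L3) extends this to all $s\in(-1,1)$. For odd $m$ we have $\Sigma_m=0$, because $\Sigma$ is $\pi$-periodic by (2.6). Fejér summation now gives $\mathsf t(\Sigma(\phi))\ge T'$.

Every pair of unit vectors with $\theta'\ne\pm\theta$ has the form $(\theta_\phi,\theta_{\phi+\pi})$, and $a$ is arbitrary. So the inverse Laplace transform of $\mathcal A(\theta,\theta')$ is antisymmetric for $t<T'$. By (2.6) it then annihilates both $\theta$ and $\theta'$. An antisymmetric $3\times3$ matrix with two independent null vectors is zero. By continuity, $\mathsf t(\mathcal A(\theta,\theta',\cdot))\ge T'$ for all $\theta,\theta'\in S^2$.

It remains to return to the near field. For a spherical harmonic $Y$ of degree $l$ and $|x'|<r$, the addition theorem gives
$$
\int_{S^2}\Phi(r\theta-x')Y(\theta)\,d\theta=\frac{e^{-\tau r}}{4\pi r}\,\pi_l\Big(\frac1{\tau r}\Big)\int_{S^2}e^{\tau\theta\cdot x'}Y(\theta)\,d\theta,
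$$
where $\pi_l$ is a polynomial. Apply this to both variables in (2.4). Every spherical harmonic coefficient of $W(r\theta,r'\theta',\cdot)$, with $r,r'>R$, then has $\mathsf t\ge T'+r+r'$.

Since $R$ can be taken arbitrarily close to $R_0$, we get $\mathsf t(W(x,y,\cdot))\ge T'$ on $G\times G$. This proves the assertion for currents compactly supported in $G$, and the general case follows by density. ∎

### 2.3 Proof of Corollary 1.2

Let $O=\{|x|<R_0+2\}$. Let $E_1$ solve the source-free system for the first medium in $O$, with smooth tangential boundary values that vanish near $t=0$. Take $\chi_0\in C_c^\infty(O)$ equal to $1$ on $\{|x|\le R_0+1\}$.

Then $\chi_0E_1$ is the electric field generated in the first medium by a current supported in $\{R_0+1\le|x|<R_0+2\}$. Let $\tilde E$ be the field generated by the same current in the second medium. Theorem 1.1 gives $\tilde E=\chi_0E_1$ for $|x|>R_0$ and $t<T-C$.

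The field $\tilde E+(1-\chi_0)E_1$ solves the source-free system for the second medium in $O$. For $t<T-C$ it equals $E_1$ near $\partial O$. Hence the admittance maps $\nu\times E\mapsto\nu\times H$ on $\partial O$ agree for $t<T-C$.

For (i) we use the theorem of Kurylev, Lassas and Somersalo [21]. For smooth lossless media with scalar wave impedance, the admittance map on a time interval longer than twice the largest travel time to the boundary determines the travel time metric and the wave impedance, up to an isometry fixing the boundary. Here the metrics are $\epsilon_j\mu_j\,dx^2$. The isometry is therefore conformal, and it is the identity by Liouville's theorem. This gives (i).

For (ii), take Laplace transforms and continue meromorphically in $\tau$. The time-harmonic boundary maps then agree at all but a discrete set of positive frequencies. By Ola, Päivärinta and Somersalo [26], the map at one non-resonant frequency determines smooth scalar $\epsilon,\mu,\sigma$ that have the background values near the boundary. ∎

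### 2.4 Proof of Theorem 1.3

Take $G=\Omega_1\cap\Omega_2$ and put
$$
u(p,\tau)=a\cdot W(p,p,\tau)a.
$$
The mean value theorem for $\Delta-\tau^2$ gives $V=m_\eta(\tau)^2u$, where
$$
m_\eta(\tau)=\pi\int_{-\eta}^{\eta}(\eta^2-t^2)e^{-\tau t}\,dt.
$$
Since $\mathsf t(m_\eta)=-\eta$, condition (2.5) becomes $\mathsf t(u(p,\cdot))\ge2L$ for $p\in K$. Let $d_G(p)$ be the infimum of the lengths of paths in $G$ from $K$ to $p$.

**Lemma 2.3.** *If $K$ is nowhere pluripolar and $\mathsf t(u(p,\cdot))\ge2L$ on $K$, then $\mathsf t(u(p,\cdot))\ge2L-2d_G(p)$ for every $p\in G$.*

Let $u_j$ be defined like $u$, but comparing the obstacle $(D_j,\lambda_j)$ with the vacuum. Then $u=u_1-u_2$.

**Lemma 2.4.** *Let $n\in S^2$ and $s>0$. Then*
$$
\lim_{h\to+0}h^2u_j(z+hn,s/h)=
\begin{cases}0,& z\in\Omega_j,\\ g(\lambda_j(z),s),& z\in\partial D_j,\ n=\nu_j(z).\end{cases}
$$
*The function $g$ depends otherwise only on $a\cdot n$. It is strictly decreasing in $\lambda$. For each $\lambda>0$ it is negative when $s$ is small.*

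Suppose that the points $p_h=z+hn$ lie in $G$ for small $h$, with $\operatorname{dist}(p_h,\partial G)\ge h/2$ and $d_G(p_h)\le L-\delta$ for some $\delta>0$. Then Lemma 2.3, (2.3) and (L1) give
$$
h^2|u(p_h,s/h)|\le C_sh^{-1}e^{-2\delta(s/h-1)}\longrightarrow0\qquad(h\to+0).\tag{2.8}
$$

Consider a path in $\Omega_1$ that starts on $K$ and has length less than $L$. Suppose that it meets $\overline{D_2}$, for the first time at $z$. Then $z\in\partial D_2\cap\Omega_1$.

Near $z$, the set $G$ coincides with the $C^1$ graph domain $\Omega_2$, in which nearby points are joined by short paths. So (2.8) applies with $n=\nu_2(z)$. But by Lemma 2.4 the limit of $h^2u(p_h,s/h)$ is $-g(\lambda_2(z),s)$, which is nonzero for small $s$. This is a contradiction.

Hence every such path stays in $\Omega_2$, and the same holds with the indices exchanged. This proves the first equality of sets, and $d_1=d_2=d_G$ on the common set.

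Now let $z\in\partial D_1$ with $d_1(z)<L$. All points of $\Omega_1$ near $z$ satisfy $d_1<L$, so they lie in $\Omega_2$. Thus $z\in\overline{\Omega_2}$ and $d_2(z)<L$. The first equality rules out $z\in\Omega_2$, so $z\in\partial D_2$.

By symmetry, $\Omega_1$ and $\Omega_2$ coincide near $z$. Applying (2.8) and Lemma 2.4 once more gives $g(\lambda_1(z),s)=g(\lambda_2(z),s)$. Therefore $\lambda_1(z)=\lambda_2(z)$.

Finally, if $d_j<L$ on $\partial D_j$ for both $j$, then $\partial D_1=\partial D_2$. Each $\Omega_j$ is the unbounded component of the complement of this surface, so $D_1=D_2$. ∎

## 3. Proof of Lemmas 2.1 and 2.2

### 3.1 Analytic continuation with a bounded loss of time

For $k>0$ define
$$
\mathcal G_kF(t)=\frac1{2\pi i}\int_{\operatorname{Re}\tau=1}e^{\tau t+\tau^2/4k}F(\tau)\,d\tau.
$$
If $F$ is the Laplace transform of a distribution, then $\mathcal G_kF$ is the convolution of that distribution with $\sqrt{k/\pi}\,e^{-kt^2}$. It converges to the distribution as $k\to\infty$.

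**Lemma 3.1.** *Let $\mathcal O$ be a connected complex manifold. Let $\mathcal K,\mathcal L\subset\mathcal O$ be compact, with $\mathcal K$ non-pluripolar, and let $A>0$. There is $C=C(\mathcal O,\mathcal K,\mathcal L,A)$ with the following property.*

*Let $F$ be holomorphic on $\mathcal O\times\{\operatorname{Re}\tau>0\}$. Suppose that, for some $C',N$ and all $\operatorname{Re}\tau\ge1$,*
$$
|F(z,\tau)|\le C'e^{A|\tau|}\ \ (z\in\mathcal O),\qquad
|F(z,\tau)|\le C'|\tau|^Ne^{-T\operatorname{Re}\tau}\ \ (z\in\mathcal K).
$$
*Then $\mathcal G_kF(z,t)\to0$ as $k\to\infty$, uniformly for $z\in\mathcal L$ and locally uniformly for $t<T-C$.*

*Proof.* There is $\vartheta\in(0,1)$ such that
$$
\sup_{\mathcal L}|g|\le\Big(\sup_{\mathcal K}|g|\Big)^{\vartheta}\Big(\sup_{\mathcal O}|g|\Big)^{1-\vartheta}
$$
for all bounded holomorphic $g$. Indeed, the regularized relative extremal function of a non-pluripolar set in a coordinate ball is negative [20, §4.5]. This gives the inequality on a smaller ball, and a chain of three-ball inequalities carries it to $\mathcal L$.

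Integrating on $\operatorname{Re}\tau=1$ gives $|\mathcal G_kF|\le C''\sqrt k\,e^{A^2k}$ on $\mathcal O$. For $z\in\mathcal K$ and $t<T$, move the line to $\operatorname{Re}\tau=2k(T-t)$. This gives $|\mathcal G_kF|\le C''k^{N+1}e^{-k(T-t)^2}$ for large $k$. The conclusion follows with $C=A/\sqrt\vartheta$. ∎

### 3.2 Proof of Lemma 2.1

Put $R_1=R+\ell$. By (2.4), for $|p|>R_1$,
$$
V(c,\tau)=\int_B\int_B\iint\Phi(p-X)\Phi(p-Y)\,a\cdot\rho(x,y,\tau)a\;dx\,dy\,dx''dy'',\tag{3.1}
$$
where $X=x-Qx''$ and $Y=y-Qy''$. Both have length at most $R_1$.

*Step 1. From $K$ to all configurations.* Choose $R_2$ with $R_1<R_2\le\min(2R_1,\min_K|p|)$. Write $p=\omega/\varrho$ with $\omega\in S^2$ and $0<\varrho\le1/R_2$. The functions
$$
\varrho|p-X|=\sqrt{1-2\varrho\,\omega\cdot X+\varrho^2X\cdot X}\qquad\text{and}\qquad |p-X|-1/\varrho
$$
are real-analytic up to and including $\varrho=0$, and the first is bounded away from zero. Hence
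$$
F=\varrho^{-2}e^{2\tau/\varrho}V
$$
extends holomorphically to a connected complex neighbourhood $\mathcal O$ of the compact connected set
$$
\mathcal L=\{(\varrho,\omega,Q,a)\}=[0,1/R_2]\times S^2\times SO(3)\times S^2.
$$
On $\mathcal O$ we have $|F|\le C'e^{A|\tau|}$. Both $\mathcal O$ and $A$ depend only on the geometry. On $\mathcal L$ itself, $|F|\le C'|\tau|^Ne^{2R_1\operatorname{Re}\tau}$.

On the image of $K$ we have $\mathsf t(F)\ge T-2\max_K|p|$. By (L1) and Lemma 3.1, $\mathsf t(F)\ge T_1$ on all of $\mathcal L$, where $T-T_1$ depends only on the geometry.

Thus $V$ and $\nabla_pV$ have $\mathsf t\ge T_1+2|p|$ for $|p|\ge R_2$. Combining this with (3.1) and (L1), and increasing $N$, we get
$$
|\nabla_pV|\le C'|\tau|^N|p|^{-2}e^{-(T_1+2|p|)\operatorname{Re}\tau}\qquad(|p|\ge R_2,\ \operatorname{Re}\tau\ge1).\tag{3.2}
$$

*Step 2. Integration over planes.* Fix $e,Q,a$. For real $z\ge R_2$ put
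$$
b(z,\tau)=-\frac{4\pi}{\tau}e^{2\tau z}\int_{p\cdot e=z}e\cdot\nabla_pV\,dp.
$$
By (3.2),
$$
|b(z,\tau)|\le C'|\tau|^Ne^{-T_1\operatorname{Re}\tau}\qquad(\operatorname{Re}\tau\ge1).\tag{3.3}
$$

Take coordinates with $e=e_3$. For real $\tau>0$, Weyl's formula is
$$
\Phi(x)=\frac1{4\pi^2}\int_{\mathbb R^2}\frac{e^{i\xi\cdot(x_1,x_2)-\kappa|x_3|}}{2\kappa}\,d\xi,\qquad \kappa=\sqrt{\tau^2+|\xi|^2}.\tag{3.4}
$$
Use Parseval's identity and substitute $\kappa=\tau s$, $\xi=\tau\sqrt{s^2-1}\,\omega_\phi$. This gives
$$
\int_{p_3=z}\Phi(p-X)\Phi(p-Y)\,dp=\frac1{16\pi^2}\int_1^\infty e^{-2\tau sz}\int_0^{2\pi}e^{\tau(\theta_\phi\cdot X+\theta_{\phi+\pi}\cdot Y)}\,d\phi\,\frac{ds}s.
$$
The inner integral is even in $\sqrt{1-s^2}$, so it is entire in $s$. The same is true of $M$. Differentiating in $z$ and using (3.1), we find
$$
b(z,\tau)=\int_0^\infty e^{-2\tau rz}M(1+r,\tau)\,dr\qquad(\tau>0).\tag{3.5}
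$$

*Step 3. From $s>1$ to real directions.* Since $|s|+|1-s^2|^{1/2}\le2|s|+1$, we have
$$
|M(1+r,\tau)|\le C'|\tau|^Ne^{(6+4|r|)R_1|\tau|}\qquad(r\in\mathbb C,\ \operatorname{Re}\tau\ge1).
$$
Write $M(1+r,\tau)=\sum_nc_n(\tau)r^n$. Cauchy's estimates and Stirling's formula give
$$
n!\,|c_n(\tau)|\le C'\sqrt{n+1}\,|\tau|^Ne^{6R_1|\tau|}(4R_1|\tau|)^n.
$$
Integrating (3.5) term by term, we obtain
$$
b(z,\tau)=\sum_{n\ge0}\frac{n!\,c_n(\tau)}{(2\tau z)^{n+1}}\tag{3.6}
$$
for real $z>2R_1$ and real $\tau$. By analyticity, (3.6) holds for all $\operatorname{Re}\tau>0$.

The series extends $b$ holomorphically to complex $|z|>2R_1$. For $|z|\ge3R_1$ it is bounded by $C'|\tau|^Ne^{6R_1|\tau|}$. Taking residues in (3.6) gives
$$
M(s,\tau)=\frac1{\pi i}\oint_{|z|=4R_1}\tau e^{2\tau(s-1)z}\,b(z,\tau)\,dz.\tag{3.7}
$$

Let $-1<s<1$. Apply Lemma 3.1 to the integrand of (3.7), with
$$
\mathcal O=\{3R_1<|z|<6R_1\},\qquad\mathcal K=[4R_1,5R_1],\qquad\mathcal L=\{|z|=4R_1\}.
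$$
We may take $A=31R_1$, and the hypothesis on $\mathcal K$ is (3.3). It follows that $\mathcal G_kM(s,\cdot)\to0$ locally uniformly for $t<T_1-C$, where $C$ depends only on $R_1$.

For these $s$ the directions $\theta_\phi$ are real, so $M(s,\cdot)$ is the Laplace transform of a distribution. That distribution therefore vanishes for $t<T_1-C$. ∎

### 3.3 Proof of Lemma 2.2

Suppose that, for some $e$ and some even $m$, $\Pi_m=0$ at $s=0$ for all $Q$ and all $\tau>0$. We show that $B$ is radial. Put
$$
\Psi(\zeta)=\beta(\zeta)\beta(-\zeta).
$$
This is an even entire function with $\Psi(0)>0$.

*Step 1. $\Psi$ has bounded angular degree.* By assumption, the functional
$$
Y\mapsto\int_0^{2\pi}e^{-im\phi}Y(\omega_\phi)\,d\phi
$$
annihilates every rotation of the function $\theta\mapsto\Psi(\tau\theta)$ on $S^2$. By irreducibility, it annihilates the whole space of spherical harmonics of degree $l$ whenever that function has a nonzero component of degree $l$.

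For even $l\ge|m|$ it does not annihilate this space, because the associated Legendre function satisfies $P_l^{|m|}(0)\ne0$. Odd degrees do not occur, since $\Psi$ is even. So only degrees $l<|m|$ occur.

Consequently, if $R_\phi$ denotes rotation about any fixed axis through the origin, then $\phi\mapsto\Psi(R_\phi\zeta)$ is a trigonometric polynomial of degree less than $|m|$. This holds for real $\zeta$, and hence for all complex $\zeta$.

*Step 2. Factorization.* Take the axis to be the $x_3$-axis. Put $z=x_1+ix_2$, and use coordinates in which
$$
\beta(\zeta_+,\zeta_-,\zeta_3)=\int_B\exp(-\zeta_+z-\zeta_-\bar z-\zeta_3x_3)\,dx.
$$
Rotations multiply $\zeta_\pm$ by $e^{\pm i\phi}$. For $(q,\zeta_3)\in\mathbb C^*\times\mathbb C$ consider
$$
g(\xi)=\beta(\xi,q/\xi,\zeta_3),\qquad\xi\in\mathbb C^*.
$$

By Step 1, $\Psi(\xi,q/\xi,\zeta_3)$ is a Laurent polynomial in $\xi$, with coefficients holomorphic in $(q,\zeta_3)$. Among the coefficients that are not identically zero, take the highest and the lowest, and let $Z$ be the union of their zero sets. For $(q,\zeta_3)\notin Z$, the function $g$ has finitely many zeros, and locally they stay in a fixed compact annulus.

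Since $|g|\le C\exp\ell(|\xi|+|q/\xi|+|\zeta_3|)$, Hadamard's theorem on $\mathbb C^*$ gives
$$
g(\xi)=e^{-\alpha\xi-\alpha'q/\xi}\,\xi^kP(\xi),\qquad|\alpha|,|\alpha'|\le\ell.
$$
Here $k\in\mathbb Z$, and $P$ is a polynomial with $P(0)\ne0$.

The numbers $k$, $\deg P$, $\alpha$ and $\alpha'q$ are given by integrals of $g'/g$, $\xi g'/g$ and $g'/(\xi g)$ over small and large circles. So they are holomorphic off $Z$. The complement of $Z$ is connected, so $k$ and $\deg P$ are constant. The functions $\alpha$ and $\alpha'$ are bounded, so they are constant by the theorems of Riemann and Liouville.

It follows that $e^{\alpha\zeta_++\alpha'\zeta_-}\beta$ has only finitely many Fourier modes under the rotations.

*Step 3. Conclusion.* We have $\overline{\beta(\zeta_+,\zeta_-,\zeta_3)}=\beta(\bar\zeta_-,\bar\zeta_+,\bar\zeta_3)$. So $e^{\bar\alpha'\zeta_++\bar\alpha\zeta_-}\beta$ also has finitely many modes. The quotient of the two functions is then rational in $\xi$, which forces $\alpha'=\bar\alpha$.

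Now $e^{\alpha\zeta_++\bar\alpha\zeta_-}\beta$ is the transform of the translate $B-(\operatorname{Re}\alpha,\operatorname{Im}\alpha,0)$. So, on almost every circle about a certain line parallel to the axis, $\chi_B$ is a trigonometric polynomial. It takes only the values $0$ and $1$, so it is constant on these circles.

Thus $\chi_B$ is invariant under rotation about this line, which must contain the centroid of $B$. The direction of the axis was arbitrary. Hence $B$ is radial about its centroid. ∎

## 4. Proof of Lemmas 2.3 and 2.4

### 4.1 Proof of Lemma 2.3

*Step 1. From $K$ to an open set.* Let $q\in K$ and $\delta>0$. Use (2.4) with a compactly supported $\chi$ equal to $1$ near $q$. It shows that $u(\cdot,\tau)$ extends holomorphically to a complex ball $U$ about $q$, independent of $\tau$, and that $|u|\le Ce^{A\tau}$ there for real $\tau\ge1$. We may take the radius of $U$ less than $\delta$. Put
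$$
w_n(p)=\sup_{\tau\ge n}\frac1\tau\log|u(p,\tau)|,
$$
and let $w_n^*$ be its upper semicontinuous regularization.

By the Bedford–Taylor theorem on negligible sets [20, §4.7], each set $\{w_n<w_n^*\}$ is pluripolar. So is their union. Choose $p_0\in K\cap U$ outside this union.

By (L1), $w_n^*(p_0)=w_n(p_0)<-2L+\delta$ for large $n$. Upper semicontinuity gives $w_n<-2L+\delta$ near $p_0$. Applying (L1) again, we get $\mathsf t(u(p,\cdot))\ge2L-\delta$ for all real $p$ near $p_0$.

*Step 2. The analytic wave front set.* Let $w(x,y,t)$ be the inverse Laplace transform of $\tau^{-5}a\cdot Wa$. By (2.2) and (2.3), it is continuous and satisfies
$$
\partial_t^2w=\Delta_xw=\Delta_yw.
$$
Hence the covectors $(\xi,\xi',\omega)$ in $WF_A(w)$ satisfy $|\xi|=|\xi'|=|\omega|\ne0$ [12, Theorem 8.6.1].

None of them is conormal to $\{x=y\}$. So the pull-back theorem [12, Theorem 8.5.1] applies to $w_0(p,t)=w(p,p,t)$. It shows that
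$$
|\Xi|\le2|\omega|\quad\text{for every covector }(\Xi,\omega)\text{ in }WF_A(w_0).\tag{4.1}
$$
We combine this with the microlocal Holmgren theorem [12, Theorem 8.5.6′]. It states that, if the support of a distribution touches a $C^2$ hypersurface from one side, then the conormal at the point of contact belongs to $WF_A$.

*Step 3. Propagation.* Suppose that $w_0=0$ for $|p-p_0|<r_0$ and $t<T_0$. Let $r=|p_1-p_0|>0$, and assume that the closed ball of radius $r$ about $p_0$ lies in $G$. We claim that
$$
w_0(p_1,t_1)=0\qquad\text{for }t_1<T_0-2r.\tag{4.2}
$$

Choose $l$ with $2r<l<T_0-t_1$. Choose a smooth function $\psi$ on $[t_1-l,t_1+l]$ such that $0<\psi\le r=\psi(t_1)$, $|\psi'|<1/2$, and $\psi<r_0$ at both end points.

Suppose that $\operatorname{supp}w_0$ meets the compact set $\{|t-t_1|\le l,\ |p-p_0|\le\psi(t)\}$. Minimize $|p-p_0|/\psi(t)$ over the intersection, and call the minimum $s\le1$. At a minimum point we have $|p-p_0|\ge r_0$, so $t$ is not an end point.

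At this point the support touches the hypersurface $|p-p_0|=s\psi(t)$ from one side. The conormal has $|\Xi|=1$ and $|\omega|=s|\psi'|<1/2$. This contradicts (4.1) and proves (4.2).

The same conclusion holds at all points near $p_1$, so the argument can be repeated along any polygonal path in $G$ with short enough edges. Starting from Step 1 and letting $\delta\to0$, we obtain the lemma. ∎

### 4.2 Proof of Lemma 2.4

We drop the index $j$ and take coordinates with $z=0$ and $n=e_3$.

*Step 1. Rescaling.* Under $x\mapsto x/h$, problem (2.1) with $\tau=s/h$ becomes the same problem in $\Omega_h=\Omega/h$, with $\tau=s$ and impedance $\lambda(h\,\cdot)$. The Green tensor is multiplied by $h^2$.

Let $E_h$ solve the rescaled problem with $J=\chi_{\{|x-e_3|<1/2\}}a$. Let $E^0$ be the corresponding solution in vacuum. For small $h$, the mean value theorem gives
$$
\int J\cdot(E_h-E^0)\,dx=m_{1/2}(s)^2\,h^2u(he_3,s/h).\tag{4.3}
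$$
By coercivity, $E_h$ is bounded in $X(\Omega_h)$.

Let $0\in\partial D$. On any fixed ball and for small $h$, $\Omega_h$ is given by $x_3>\varphi_h(x_1,x_2)$, where $\varphi_h\to0$ in $C^1$. Pull $E_h$ back as a one-form by the map $x\mapsto x+\varphi_h(x_1,x_2)e_3$. This operation preserves the space $X$ locally. It turns (2.1) into a problem on the half-space whose coefficients converge locally uniformly to the vacuum coefficients and to the constant impedance $\lambda(0)$. The transformed currents converge to $J$ in $L^2$.

Any local weak limit of the pulled-back fields belongs to $X(\mathbb R^3_+)$. It satisfies the half-space version of (2.1) for all compactly supported test fields. These are dense in $X(\mathbb R_+^3)$, so the limit is the unique half-space solution. Hence (4.3) converges to the same expression for the half-space.

If $0\in\Omega$, the same argument applies without flattening. The limit field is then $E^0$, and (4.3) tends to $0$.

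*Step 2. The half-space.* The vacuum Green tensor is $(s-s^{-1}\nabla\nabla)\Phi$. By (3.4), below the source it is a superposition of waves $e^{i\xi\cdot(x_1,x_2)+\kappa x_3}$, with the polarization matrix
$$
s\,(e_{\rm TE}e_{\rm TE}^T+e_{\rm TM}e_{\rm TM}^T),\qquad
e_{\rm TE}=(\hat\xi^\perp,0),\qquad e_{\rm TM}=\frac1s(\kappa\hat\xi,-i|\xi|).
$$
Here $\hat\xi=\xi/|\xi|$ and $\kappa=\sqrt{s^2+|\xi|^2}$.

The reflected waves are proportional to $e^{i\xi\cdot(x_1,x_2)-\kappa x_3}$, with polarizations $e_{\rm TE}$ and $\overline{e_{\rm TM}}$. For their amplitudes, the condition $e_3\times H=\lambda E_T$ reads
$$
\kappa(1-r_{\rm TE})=\lambda s(1+r_{\rm TE}),\qquad s(1-r_{\rm TM})=\lambda\kappa(1+r_{\rm TM}).
$$
Therefore
$$
r_{\rm TE}=\frac{\kappa-\lambda s}{\kappa+\lambda s},\qquad r_{\rm TM}=\frac{s-\lambda\kappa}{s+\lambda\kappa}.
$$
The superposition of the reflected waves lies in $X(\mathbb R_+^3)$, so it is the scattered part of the half-space solution. Evaluating it at $e_3$, with $a=(a',a_3)$, we obtain
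$$
g(\lambda,s)=\frac1{8\pi^2s}\int_{\mathbb R^2}\frac{e^{-2\kappa}}{\kappa}\Big\{r_{\rm TE}\,s^2(a'\cdot\hat\xi^\perp)^2+r_{\rm TM}\big(\kappa^2(a'\cdot\hat\xi)^2+|\xi|^2a_3^2\big)\Big\}\,d\xi.
$$

Both reflection coefficients are strictly decreasing in $\lambda$. Their weights are nonnegative, and the second weight is positive almost everywhere. So $g$ is strictly decreasing in $\lambda$.

As $s\to0$ we have $r_{\rm TM}\to-1$. By dominated convergence,
$$
s\,g(\lambda,s)\longrightarrow-\frac1{8\pi^2}\int_{\mathbb R^2}e^{-2|\xi|}\,|\xi|\big((a'\cdot\hat\xi)^2+a_3^2\big)\,d\xi<0.\qquad∎
$$

## 5. Proof of Proposition 1.4

Let $d=2^q$ and $N=d^n$. For points $z_1,\dots,z_N\in\mathbb C^n$ put
$$
\Delta=\det(z_i^k),\qquad k\in\{0,\dots,d-1\}^n.
$$
On a bounded set, $|\Delta|\le C^{Nd}$.

*Step 1. A criterion.* We claim that, if $K$ is compact and pluripolar, then
$$
\frac1{Nd}\log\max_{z_i\in K}|\Delta|\longrightarrow-\infty\qquad(d\to\infty).\tag{5.1}
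$$
Let $\|\cdot\|$ be the maximum norm on the unit polydisc. By Siciak's theorem [20, §§5.1–5.2], for each $A$ there is a polynomial $P$, of some degree $l\ge1$, with $\max_K|P|\le e^{-Al}\|P\|$.

For large $d$ put $k=\lfloor d/2l\rfloor$. Consider the products $P^kP_1$, where $P_1$ has degree less than $d/2$ in each variable. They form a subspace of dimension $N/2^n$ of the polynomials used in $\Delta$.

Gelfond's inequality gives $\|P^kP_1\|\ge C^{-d}\|P\|^k\|P_1\|$. So on this subspace the maximum on $K$ is at most $C^de^{-Ad/4}$ times the norm, with $C$ independent of $A$.

The matrix $(z_i^k)$ therefore has at least $N/2^n$ singular values that are at most $C^de^{-Ad/4}$. All the others are at most $C^d$. This proves (5.1).

*Step 2. The perturbation.* Index the intervals $I_\alpha$ of the middle-thirds Cantor construction by binary words $\alpha$. For $|\alpha|=j$, let $\psi_\alpha$ be a rescaled copy of a fixed bump function. We choose it equal to $1$ on $I_{\alpha0}$ and equal to $0$ on all other intervals of generation $j+1$.

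Let $X_\alpha$ be independent and uniformly distributed in $[-1,1]$. Let $i(j)$ run cyclically through $1,\dots,n$, and let $0<\delta<1$. Put
$$
\varphi=\sum_{j\ge0}\delta_j\sum_{|\alpha|=j}X_\alpha\psi_\alpha\,e_{i(j)},\qquad\delta_j=\delta e^{-j^2}.
$$
The $k$-th derivative of the $j$-th term is $O(\delta_j3^{jk})$. So $\varphi$ ranges over a compact subset of $C^\infty$, which is as small as we wish when $\delta$ is small.

*Step 3. A lower bound for $\Delta$.* Take for the $z_i$ the values of $\gamma_0+\varphi$ at the left end points of the $N$ intervals of generation $nq$.

For $|\alpha|=j\le nq$, let $\Delta_\alpha$ be the determinant formed from the $N_j=2^{-j}N$ points that come from $I_\alpha$. Its exponents run over the box obtained from $\{0,\dots,d-1\}^n$ by halving the sides $i(0),\dots,i(j-1)$ in turn. Then $\Delta_\emptyset=\Delta$, and $\Delta_\alpha=1$ for $|\alpha|=nq$. Each $\Delta_\alpha$ is unchanged by a common translation of its points.

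Let $|\alpha|=j<nq$. The side to be halved next has length $2h$, where $h=d\,2^{-\lfloor j/n\rfloor-1}$. The quantity $X=\delta_jX_\alpha$ translates the points from $I_{\alpha0}$ in the direction $e_{i(j)}$, and it leaves the points from $I_{\alpha1}$ fixed. We claim that, as a polynomial in $X$,
$$
\Delta_\alpha=\pm X^{hN_j/2}\,\Delta_{\alpha0}\Delta_{\alpha1}+\text{terms of lower degree}.\tag{5.2}
$$

To see this, write $x$ for the coordinate $i(j)$. Replace the basis $\{x^k\}_{k<2h}$ by
$$
\{(x-X)^hx^k\}_{k<h}\cup\{x^h(x-X)^k\}_{k<h}.
$$
This change of basis has determinant $\pm X^{h^2}$, the resultant of $(x-X)^h$ and $x^h$. It is made $N_j/2h$ times, once for each monomial in the other variables. So it multiplies $\Delta_\alpha$ by $\pm X^{hN_j/2}$.

At a fixed point, the first family equals $(-X)^hx^k+O(X^{h-1})$ and the second is $O(X^{h-1})$. At a translated point $x=X+y$, the first family is $O(X^{h-1})$ and the second equals $X^hy^k+O(X^{h-1})$. The new determinant is therefore $\pm X^{hN_j}(\Delta_{\alpha0}\Delta_{\alpha1}+O(1/X))$. This proves (5.2).

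For every $b\in\mathbb C$ we have $\mathbb E\log|X-b|\ge\log\delta_j-1$. Factoring the polynomial (5.2) gives
$$
\mathbb E\log|\Delta_\alpha|\ge\mathbb E\log|\Delta_{\alpha0}|+\mathbb E\log|\Delta_{\alpha1}|-\frac{hN_j}2\Big(1+\log\frac1{\delta_j}\Big).
$$
Summing over all words, we obtain
$$
\mathbb E\log|\Delta|\ge-Nd\sum_{j\ge0}2^{-\lfloor j/n\rfloor}\Big(1+j^2+\log\frac1\delta\Big)\ge-C'Nd.
$$
Since also $|\Delta|\le C^{Nd}$, Fatou's lemma shows that almost surely $\limsup_d(Nd)^{-1}\log|\Delta|>-\infty$. By (5.1), the image of $\gamma_0+\varphi$ is almost surely non-pluripolar.

Finally, add independent copies of this construction, one for each rational subinterval, with amplitudes decreasing fast enough. Conditioning on all copies but one shows that almost surely no subarc is pluripolar. ∎

## 6. Conclusions and further problems

The enclosure method extracts a distance from the leading exponential behaviour of the indicator function. We have shown that the same functions, collected along a generic path, determine all of an obstacle that the wave has had time to reach and return from, together with its impedance. Once the antenna is not radial, they determine the complete response of any reciprocal scatterer. Multiple scattering is fully included in both statements.

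The following questions remain open.

1. Our hypothesis on $K$ excludes straight lines, planes and spheres, which are pluripolar. Some restriction is needed, since records on a plane, with $a$ parallel to it, cannot distinguish an obstacle from its mirror image. Backscattering on a sphere surrounding the scatterer, and far-field backscattering, are not settled here.
2. We do not know whether Theorem 1.1 holds for a ball. In that case only the Fourier mode $m=0$ appears in (2.7).
3. The constant in Theorem 1.1 is not sharp. A local version with optimal time, like Theorem 1.3, would be desirable.
4. These are uniqueness theorems, and the proofs use analytic continuation. We give no stability estimate.

## References

[1] J. Boman and E. T. Quinto, Support theorems for real-analytic Radon transforms, *Duke Math. J.* 55 (1987), 943–948.

[2] L. Borcea, J. Garnier, A. V. Mamonov and J. Zimmerling, Quantitative synthetic aperture radar inversion, arXiv:2601.20583.

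[4] D. Coman, N. Levenberg and E. A. Poletsky, Quasianalyticity and pluripolarity, *J. Amer. Math. Soc.* 18 (2005); arXiv:math/0402381.

[6] K. Diederich and J. E. Fornæss, A smooth curve in $\mathbb C^2$ which is not a pluripolar set, *Duke Math. J.* 49 (1982), 931–936.

[7] V. Druskin, S. Moskow and M. Zaslavsky, Reduced order modeling inversion of monostatic data in a multi-scattering environment, arXiv:2211.08319.

[12] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, 2nd ed., Springer, 1990.

[13] B. R. Hunt, T. Sauer and J. A. Yorke, Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces, *Bull. Amer. Math. Soc.* 27 (1992), 217–238.

[14] M. Ikehata, The enclosure method for inverse obstacle scattering using a single electromagnetic wave in time domain, *Inverse Probl. Imaging* 10 (2016), 131–163.

[15] M. Ikehata, On finding an obstacle with the Leontovich boundary condition via the time domain enclosure method, *Inverse Probl. Imaging* 11 (2017), 99–123.

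[16] M. Ikehata, On finding the surface admittance of an obstacle via the time domain enclosure method, *Inverse Probl. Imaging* 13 (2019); arXiv:1706.02455.

[17] V. Isakov, On uniqueness in the inverse transmission scattering problem, *Comm. Partial Differential Equations* 15 (1990), 1565–1586.

[18] R. E. Kell, On the derivation of bistatic RCS from monostatic measurements, *Proc. IEEE* 53 (1965), 983–988.

[19] A. Kirsch and R. Kress, Uniqueness in inverse obstacle scattering, *Inverse Problems* 9 (1993), 285–299.

[20] M. Klimek, *Pluripotential Theory*, Oxford University Press, 1991.

[21] Y. Kurylev, M. Lassas and E. Somersalo, Maxwell's equations with a polarization independent wave velocity: direct and inverse problems, *J. Math. Pures Appl.* 86 (2006), 237–270; see Theorem 2.1 of arXiv:math/0504320.

[22] W. Lawton, Uniqueness results for the phase-retrieval problem for radial functions, *J. Opt. Soc. Amer.* 71 (1981), 1519–1522.

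[23] N. Levenberg and B. A. Taylor, Comparison of capacities in $\mathbb C^n$, in *Analyse Complexe*, Lecture Notes in Math. 1094, Springer, 1984.

[24] J. Li and X. Liu, Inverse obstacle scattering from multi-frequency near-field backscattering data, arXiv:2604.09642.

[25] A. Majda, High frequency asymptotics for the scattering matrix and the inverse problem of acoustical scattering, *Comm. Pure Appl. Math.* 29 (1976), 261–291.

[26] P. Ola, L. Päivärinta and E. Somersalo, An inverse boundary value problem in electrodynamics, *Duke Math. J.* 70 (1993), 617–653.

[27] R. Potthast, *Point Sources and Multipoles in Inverse Scattering Theory*, Chapman & Hall/CRC, 2001.

[28] Rakesh and G. Uhlmann, Uniqueness for the inverse backscattering problem for angularly controlled potentials, *Inverse Problems* 30 (2014), 065005.

[29] L. Robbiano, Théorème d'unicité adapté au contrôle des solutions des problèmes hyperboliques, *Comm. Partial Differential Equations* 16 (1991), 789–800.

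[30] P. Stefanov and G. Uhlmann, Is a curved flight path in SAR better than a straight one?, *SIAM J. Appl. Math.* 73 (2013), 1596–1612.

[31] D. Tataru, Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem, *Comm. Partial Differential Equations* 20 (1995), 855–884.
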